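\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\bP}{\mathbf P}
\newcommand{\one}{\mathbf 1}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\avol}{\widehat{\operatorname{vol}}}
\newcommand{\Dir}{\operatorname{Dir}}

\title{Totally real points and multiplicity:\\ the theorems of Robinson and Smith in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

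\begin{document}
\maketitle

\noindent\textbf{Abstract.}
We determine the measures on $\R^n$ which are limits of Galois orbits of bounded generic sequences of totally real integral points: the only constraints are the inequalities $\int\log|f|\,d\mu\geq0$ for non-zero integer polynomials $f$. We also show that every real neighborhood of a compact set $K$ contains a Zariski dense set of such orbits, provided that the sup-norms on $K$ of integer polynomials grow exponentially with the degree. For $n=1$ these are theorems of Smith and Robinson. Versions of both results hold on smooth affine varieties.

The proof uses the plurisubharmonic envelope of the graded linear series spanned by the integer polynomials of bounded size on $K$. From it we construct real curves of large Cantor capacity.

\tableofcontents

\section{Introduction}

Let $\cU=\operatorname{Spec}R$ be a normal integral closed subscheme of an affine space over $\Z$, whose generic fiber $U$ is smooth, geometrically connected and of dimension $n\geq1$. The principal example is $R=\Z[x_1,\dots,x_n]$. We say that an integral point $x\in\cU(\overline\Z)$ lies \textit{totally in} a set $\Omega\subset U(\R)$ if all its Galois conjugates belong to $\Omega$; such a point is totally real. We study when these points are Zariski dense, and how their conjugates can be distributed.

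There is one classical obstruction, due to Fekete. Let $K\subset U(\R)$ be compact, and suppose that a non-zero $f\in R$ has sup-norm $\|f\|_K<1$. Then $f$ vanishes at all integral points lying totally in a small neighborhood of $K$, since a non-zero algebraic integer has norm at least one. We call $K$ \textit{supercritical} if this obstruction is absent with some margin, that is, if there is $c>0$ such that
\begin{equation}\label{eq_super}
\|f\|_K\geq e^{c\deg f}\qquad\text{for all } f\in R\setminus\{0\}.
\end{equation}
Here $\deg f$ is the least degree of a polynomial with rational coefficients which restricts to $f$.

On the affine line, (\ref{eq_super}) holds if the logarithmic capacity of $K$ exceeds $1$. Robinson \cite{Rob}, refining a theorem of Fekete--Szeg\H o \cite{FS}, proved that infinitely many algebraic integers then lie totally in any real neighborhood of $K$. Following Cantor \cite{Can}, Rumely \cite{Rum} extended this to all curves.

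In higher dimension, Fekete's half of the theory was developed by Chinburg \cite{Chi} and Rumely--Lau--Varley \cite{RLV}. Moret-Bailly \cite{MB} constructs totally real points in any prescribed open set, but one place has to be left free, so that integrality is lost at one prime. Chinburg--Moret-Bailly--Pappas--Taylor \cite{CMPT} give a sufficient condition in terms of finite morphisms to projective space, and Szachniewicz \cite{Sza} constructs points satisfying prescribed local conditions on average; these two results concern complex neighborhoods and do not give real conjugates. Our first result extends Robinson's theorem to every dimension.

\begin{thm}\label{thm_main}
Let $K\subset U(\R)$ be supercritical. For any open subset $\Omega$ of $U(\R)$ containing $K$, the points of $\cU(\overline\Z)$ lying totally in $\Omega$ are Zariski dense.
\end{thm}

\begin{rem}
The gap between (\ref{eq_super}) and Fekete's obstruction is already present for curves, where it contains the question about intervals of length exactly $4$; see Section \ref{sect_ex}. We say nothing about this critical case. It does not affect Corollary \ref{cor_meas} below.
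\end{rem}

We turn to the distribution of the conjugates. Let $\delta_x$ be the uniform probability measure on the Galois orbit of $x$. A sequence of points is \textit{generic} if each proper subvariety contains only finitely many of its terms. If the orbits of a generic sequence of integral points $x_k$ stay in a compact set and $\delta_{x_k}\to\mu$ weakly, then by taking norms and using upper semicontinuity one gets
\begin{equation}\label{eq_smyth}
\int\log|f|\,d\mu\geq0\qquad\text{for all } f\in R\setminus\{0\}.
\end{equation}
On the line, this observation of Smyth and Serre \cite{Ser} underlies the work on the Schur--Siegel--Smyth trace problem, and Smith \cite{Smi} proved that (\ref{eq_smyth}) is also sufficient. His theorem was extended to the complex plane by Orloski--Sardari \cite{OS} and to curves by Qu--Yang \cite{QY}.

\begin{thm}\label{thm_meas}
Let $K\subset U(\R)$ be supercritical, and let $\mu$ be a probability measure on $K$ satisfying (\ref{eq_smyth}). There is a generic sequence $x_k\in\cU(\overline\Z)$ such that $\delta_{x_k}\to\mu$ weakly, and such that for each neighborhood $\Omega$ of $K$ in $U(\R)$, the point $x_k$ lies totally in $\Omega$ for $k$ large.
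\end{thm}

Every compact subset of $\R^n$ is contained in a supercritical cube. This gives the following characterization.

\begin{cor}\label{cor_meas}
A compactly supported probability measure $\mu$ on $\R^n$ is the weak limit of $\delta_{x_k}$ for a generic sequence of totally real points $x_k\in\overline\Z^{\,n}$ with uniformly bounded conjugates if and only if $\int\log|f|\,d\mu\geq0$ for all non-zero $f\in\Z[x_1,\dots,x_n]$.
\end{cor}

Our starting point is the work of Finski \cite{Fin}. He approximates the plurisubharmonic envelope of a graded linear series by the Fubini--Study metrics of its finitely generated subseries, shows that their masses exhaust the multiplicity, and locates the Monge--Amp\`ere measure by varying the size of the sup-norm balls. We apply this scheme to
\begin{equation}\label{eq_W}
R_k:=\{f\in R:\|f\|_K\leq e^k\},\qquad W_k:=\operatorname{span}_\CC R_k .
\end{equation}
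Condition (\ref{eq_super}) ensures that $W=\oplus W_k$ is a linear series of a line bundle. It is birational, a case in which the mass formula is due to Hisamoto \cite{His}; series spanned by small sections were studied by Boucksom--Chen \cite{BC}. In place of the volumes of the balls, we count their lattice points. Both this count and the mass of the envelope are governed by the multiplicity of $W$, which forces the arithmetic Monge--Amp\`ere measure of the envelope to be carried by $K$.

We then cut $U$ down to a curve using sections of an approximation of the envelope, and check that Rumely's theorem applies to this curve. The main difficulty is that $U(\R)$ has real codimension $n$ in $U(\CC)$. For $n\geq2$ it is invisible to the Dirichlet form of any smooth K\"ahler metric, whereas we need the real points of the curve to have large capacity. We overcome this in two steps. First, we concentrate the Monge--Amp\`ere measure in a tube of radius $\delta$ around $U(\R)$. Second, we take for our curve a smoothing of a nodal curve with very many components, of which a small proportion are real. The nodes are so numerous that the real components control all the others inside the tube.

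The plan of the paper is the following. Section \ref{sect_ex} discusses examples and reduces Theorem \ref{thm_meas} to Theorem \ref{thm_main}. Section \ref{sect_env} constructs the approximations of the envelope, and Section \ref{sect_neg} proves that their intersection forms are negative. Section \ref{sect_curves} contains the analysis on the real curves. Theorem \ref{thm_main} is proved in Section \ref{sect_proof}.

\textbf{Notation.} We normalize $dd^c$ by $dd^c\log|z|=[z=0]$. For a function on a Riemann surface, $\Dir(u):=\int du\wedge d^cu$. Positive constants $c,C$ may change from line to line.

\section{Supercritical sets: three examples}\label{sect_ex}

In this section we illustrate condition (\ref{eq_super}) and explain why Theorem \ref{thm_meas} follows from Theorem \ref{thm_main}. Note that a compact set containing a supercritical one is supercritical.

\textbf{Example 1: cubes.} Let $P=\sum P_\alpha y^\alpha$ be a real polynomial. The substitution $y_i=r_i(z_i+z_i^{-1})$, $|z_i|=1$, gives
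\begin{equation}\label{eq_cheb}
\sup_{|y_i|\leq2r_i}|P(y)|\geq|P_\alpha|\,r^\alpha\qquad\text{whenever }|\alpha|=\deg P,
\end{equation}
the supremum being over real $y$. Hence $[-a,a]^n$ is supercritical for $a>2$.

\textbf{Example 2: a critical set.} Let $\cU$ be the normalization of the conic $y^2=(2x-1)(9-2x)$, and let $K=U(\R)$. Taking norms to $\Z[x]$, we see that Fekete's obstruction is absent. The conclusion of Theorem \ref{thm_main} for this $K$ would say that infinitely many algebraic integers lie totally in $[1/2,9/2]$. As far as we know, this is open.

\textbf{Example 3: families of cubes.} The following construction encodes a measure in a set.

\begin{lem}\label{lem_cubes}
Let $K$ and $\mu$ be as in Theorem \ref{thm_meas}, and let $\varphi_1,\dots,\varphi_l$ be continuous functions on $U(\R)$ with $\int\varphi_i\,d\mu=0$. Then
\[
K':=\{(x,y)\in K\times\R^l:|y_i|\leq2e^{1+\varphi_i(x)}\}
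\]
is supercritical in $\cU\times\mathbb A^l$. If all $\varphi_i$ vanish, no measure is needed.
\end{lem}

\begin{proof}
Let $f=\sum f_\alpha y^\alpha\neq0$ have degree $d$ in $y$. Apply (\ref{eq_cheb}) to some $f_\alpha\neq0$ with $|\alpha|=d$. Integrating the logarithm against $\mu$, or using $\|f_\alpha\|_K\geq1$ if the $\varphi_i$ vanish, we get $d\leq\log\|f\|_{K'}$. Since $K'$ contains the product of $K$ with a cube, $\|f_\alpha\|_K\leq C^d\|f\|_{K'}$ for all $\alpha$. By (\ref{eq_super}), $\deg f_\alpha\leq C\log\|f\|_{K'}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_meas}, assuming Theorem \ref{thm_main}]
Take finitely many continuous functions $\phi$ and a number $T>0$. Apply Lemma \ref{lem_cubes} to the functions $\varphi_i=\pm T(\phi-\int\phi\,d\mu)$. Given a neighborhood $\Omega$ of $K$ and a hypersurface of $U$, Theorem \ref{thm_main} provides an integral point $(x,y)$ lying totally in $\{x\in\Omega,\ |y_i|<e^{2+\varphi_i(x)}\}$, with $x$ off the hypersurface and all $y_i\neq0$. The norm of $y_i$ is at least one, so $\int\varphi_i\,d\delta_x\geq-2$. Thus $|\int\phi\,d\delta_x-\int\phi\,d\mu|\leq2/T$. There are only countably many hypersurfaces defined over $\Q$, and a diagonal argument concludes.
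\end{proof}

Lemma \ref{lem_cubes} also reduces the case $n=1$ of Theorem \ref{thm_main} to the case $n=2$. From now on, $n\geq2$. Enlarging $K$ and shrinking $\Omega$, we assume that $K$ has interior points in $U(\R)$, so that it is non-pluripolar, and that $\Omega$ is relatively compact. We fix compact sets $K\subset K_1\subset K_2\subset\Omega$, each contained in the interior of the next one in $U(\R)$. We also fix a conjugation-invariant compact neighborhood $K_\CC$ of $K$ in $U(\CC)$ with $K_\CC\cap U(\R)\subset K_1$.

\section{The envelope of the series of bounded integral functions}\label{sect_env}

Here we approximate the envelope of $W$ by nef arithmetic divisors. Section \ref{sect_prelim} sets up the intersection theory. In Section \ref{sect_orth} we show that the measures of the approximations are mostly carried by $K_\CC$, and in Section \ref{sect_conc} we move them close to the real locus.

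\subsection{Preliminaries from Arakelov geometry}\label{sect_prelim}

Normalize the projective closure of $\cU$, and resolve its generic fiber by normalized blow-ups centered outside $\cU$. We obtain a normal projective scheme $\cX_0\supset\cU$ with smooth generic fiber $X_0$, and a very ample effective Cartier divisor $B$ with support $\cX_0\setminus\cU$. A \textit{model} is a scheme $\cX$ with smooth generic fiber $X$, obtained from $\cX_0$ by normalized blow-ups centered outside $\cU$. Its \textit{boundary} is $\cX\setminus\cU$.

A \textit{boundary divisor} $D$ is a $\Q$-Cartier divisor supported on the boundary of a model, together with a conjugation-invariant Green function $g_D$ of $C^\infty$ type. Our convention is that $g_D+\log|t|$ is smooth if $t$ is a local equation. The curvature form $\omega_D$ equals $dd^cg_D$ on $U(\CC)$. We identify boundary divisors with their pull-backs to higher models. We write $D\geq0$ if the divisor is effective and $g_D\geq0$. A smooth function is regarded as a boundary divisor with zero divisor part; $\one$ is the constant function $1$. We put
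\[
\avol(D):=\limsup_{l\to\infty}\frac{\log\#\{f\in H^0(\cX,lD):|f|\leq e^{lg_D}\}}{l^{n+1}/(n+1)!}.
\]

We call $D$ \textit{nef} if $\omega_D\geq0$ and $D$ has non-negative degree on all vertical and horizontal curves. Products of nef divisors are non-negative on every subvariety, see \cite{Mor}. Adding a non-negative function preserves nefness as long as the curvature stays semipositive. For nef $A,A'$, Yuan's inequality \cite[Theorem 2.2]{Yua}, extended from ample to nef divisors by continuity, reads
\begin{equation}\label{eq_yuan}
\avol(A-A')\geq A^{n+1}-(n+1)A^n\cdot A'.
\end{equation}
Let $\Pi$ be a product of $n-1$ nef divisors which are big on $X$. The Hodge index theorem \cite[Theorem 1.3]{YZ} states that $D^2\cdot\Pi\leq0$ whenever $D\cdot\one\cdot\Pi=0$. Consequently,
\begin{equation}\label{eq_hodge}
(D^2\cdot\Pi)(D'^2\cdot\Pi)\leq(D\cdot D'\cdot\Pi)^2\qquad\text{if }D'^2\cdot\Pi>0.
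\end{equation}

Let $S$ be the disjoint union of $U(\CC)$ and of the finite set of boundary components of $\cX$. A boundary divisor on $\cX$ defines a function on $S$, through its Green function and its multiplicities. A product $\Theta$ of $n$ boundary divisors defines a signed measure $\mu_\Theta$ on $S$: it is the wedge product of the curvature forms on $U(\CC)$, and gives the mass $\Theta\cdot Z$ to a component $Z$. Then
\begin{equation}\label{eq_pair}
D\cdot\Theta=\int_S D\,d\mu_\Theta .
\end{equation}
The measure is positive if the factors are nef. By the projection formula, it does not charge the new components on a higher model.

Choose sections $b_0=1,b_1,\ldots\in R$ of $B$ which embed $\cX_0$, and put $g_B:=1+\frac12\log\sum|b_i|^2$. Then $B-\one$ is nef and effective, $\omega_B$ is K\"ahler on $X_0$, and $B^n\cdot Z>0$ for each boundary component $Z$ of $\cX_0$.

Finally, let $D_\alpha$ be finitely many arithmetic $\Q$-divisors with smooth Green functions $g_\alpha$, and let $\beta$ be a sufficiently divisible integer. We denote by $\max_\beta D_\alpha$ the divisor $D$ defined by $\mathcal O(\beta D)=\sum\mathcal O(\beta D_\alpha)$ on a blow-up, with the Green function $\frac1{2\beta}\log\sum e^{2\beta g_\alpha}$. It dominates each $D_\alpha$, and each subvariety lies outside the support of some $D-D_\alpha$. By convexity,
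\begin{equation}\label{eq_kato}
\omega_D\geq\sum p_\alpha\,\omega_{D_\alpha},\qquad p_\alpha:=e^{2\beta g_\alpha}\Big/\sum_{\alpha'} e^{2\beta g_{\alpha'}}.
\end{equation}
In particular, $D$ is nef if all $D_\alpha$ are.

\subsection{Multiplicity and orthogonality}\label{sect_orth}

By (\ref{eq_super}), $W$ is a graded linear series of a multiple of $B$ on $X_0$. It contains the $b_i$ in some degree $k_0$, so its Kodaira--Iitaka dimension is $n$. By Kaveh--Khovanskii \cite{KK}, see \cite[(1.3) and Theorem 3.8]{Fin}, the multiplicity
\[
\vol(W):=\lim_{k\to\infty}n!\,k^{-n}\dim W_k
\]
exists. Moreover, for any $\epsilon>0$, all large $k$, and all $l$ large in terms of $k$, the products of $l$ elements of $W_k$ span a space of dimension at least $(1-\epsilon)\dim W_{kl}$.

\begin{lem}\label{lem_count}
If a boundary divisor $D$ satisfies $g_D\leq1+\epsilon$ on $K$, then $\avol(D)\leq(1+\epsilon)^{n+1}\vol(W)$.
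\end{lem}

\begin{proof}
By (\ref{eq_super}), $R\cap W_k$ is a lattice of rank $r_k:=\dim W_k$. Its successive minima $\lambda_i$ for $\|\cdot\|_K$ lie in $[1,e^k]$, and exactly $r_j$ of them are at most $e^j$, for $j\leq k$. Henk's bound \cite{Hen} gives $\#R_k\leq2^{r_k}\prod(2e^k/\lambda_i+1)$. Hence
\[
\log\#R_k\leq r_k\log6+\sum_{j\leq k}r_j=(\vol(W)+o(1))\frac{k^{n+1}}{(n+1)!}.
\]
The small sections of $lD$ belong to $R_{\lceil(1+\epsilon)l\rceil}$.
\end{proof}

Let $m$ be a large constant, fixed in the next proof. For $0<\epsilon<1$, we call a nef boundary divisor $A$ an \textit{$\epsilon$-approximant} if its divisor part is at most $mB$ and
\[
A\geq\one,\qquad A\geq B/m,\qquad g_A\leq1+\epsilon\ \text{ on }K,\qquad A^n\cdot\one\geq\vol(W)-\epsilon .
\]
The function $g_A-mg_B$ is then $m\omega_B$-plurisubharmonic on $X_0$, and it is at most $2$ on the non-pluripolar set $K$. So it is uniformly bounded above, and there is $C_0$ such that all approximants satisfy
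\begin{equation}\label{eq_comp}
C_0^{-1}B\leq A\leq C_0B.
\end{equation}

\begin{lem}\label{lem_exist}
For every $\epsilon$ there is an $\epsilon$-approximant which is ample on its model and has K\"ahler curvature.
\end{lem}

\begin{proof}
For $f\neq0$, let $(f)$ be the divisor $-\operatorname{div}f$ with the Green function $\log|f|$. It is numerically trivial, hence nef. Put
\[
A_k:=\max\nolimits_\beta\big\{\one,\ \tfrac1k(f):f\in R_k\setminus\{0\}\big\},
\]
with $\beta$ so large that $g_{A_k}\leq1+1/k$ on $K$. This is a nef boundary divisor, and $A_k\geq\one$. Since $b_i^{\lfloor k/k_0\rfloor}\in R_k$, we have $A_k\geq cB$ for $k\geq k_0$.

By (\ref{eq_yuan}) and Lemma \ref{lem_count}, $A_k\cdot B^n\leq CA_k^{n+1}\leq C$. By (\ref{eq_pair}), the multiplicities of $A_k$ along the boundary components of $\cX_0$ are bounded. As $\cX_0$ is normal, the elements of $R_k$ are sections of $CkB$, so the divisor part of $A_k$ is at most $CB$. We fix $m>\max(C,1/c)$.

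Products of $l$ elements of $W_k$ are sections of $klA_k$, and $A_k^n\cdot\one$ is the volume of $A_k$ on the generic fiber. Therefore $\liminf A_k^n\cdot\one\geq\vol(W)$. Every model carries a nef boundary divisor $H\geq0$ which is ample and has K\"ahler curvature. It remains to add to $A_k$ a small multiple of $H$.
\end{proof}

The next statement is a relative of the orthogonality estimate of \cite{BDPP} and of the differentiability theorems in \cite{BB,Che,Fin}.

\begin{prop}\label{prop_orth}
There is $C$ such that every $\epsilon$-approximant satisfies $\int_{S\setminus K_\CC}B\,d\mu_{A^n}\leq C\sqrt\epsilon$.
\end{prop}

\begin{proof}
Let $T$ be the divisor $B$ with the Green function $\chi g_B$, where $\chi\geq0$ is smooth, vanishes on $K$ and equals $1$ outside $K_\CC$. For a large constant $m'$, the divisor $T+m'B$ is nef. Apply (\ref{eq_yuan}) to $A+t(T+m'B)$ and $tm'B$, for rational $0<t<1$. Using Lemma \ref{lem_count} and (\ref{eq_comp}), we get
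\[
(1+\epsilon)^{n+1}\vol(W)\geq\avol(A+tT)\geq A^{n+1}+(n+1)t\,A^n\cdot T-Ct^2 .
\]
On the other hand, $A^{n+1}\geq A^n\cdot\one\geq\vol(W)-\epsilon$. Letting $t\to\sqrt\epsilon$ gives $A^n\cdot T\leq C\sqrt\epsilon$, and we conclude by (\ref{eq_pair}).
\end{proof}

\subsection{Concentration near the real locus}\label{sect_conc}

We now modify the metric, using Berman's regularization of envelopes \cite{Ber}. Let $\eta,\epsilon$ be small rational numbers, and let $A$ be an $\epsilon/2$-approximant on a model $\cX$, as in Lemma \ref{lem_exist}. Let $\varrho$ be the distance to $X(\R)$ for $\omega_A$.

\begin{prop}\label{prop_conc}
There is $C_A$ such that for every small $\delta>0$ there are an $\epsilon$-approximant $A_\delta=A+w_\delta$, with $w_\delta$ a smooth function, and a measure $0\leq\mu_\delta\leq\omega_{A_\delta}^n$, with the following properties.
\begin{enumerate}
\item[a)] $0\leq w_\delta\leq C_A$, and $A_\delta-\frac\epsilon2A$ is nef.
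\item[b)] $\mu_\delta$ is supported in $K_\CC\cap\{\varrho\leq C_A\delta\}$, and $\mu_\delta\leq C_A\delta^{-n}\omega_A^n$.
\item[c)] $\int_S B\,d(\mu_{A_\delta^n}-\mu_\delta)\leq C\sqrt\epsilon$, with $C$ independent of $A$, $\epsilon$ and $\delta$.
\item[d)] The metric of a very ample multiple of $A_\delta+\eta B$ is the Fubini--Study metric of a conjugation-invariant Hermitian product.
\end{enumerate}
\end{prop}

\begin{proof}
Let $h$ be a conjugation-invariant smooth function comparable to $\varrho^2$. By the Aubin--Yau theorem \cite{Yau}, there is a unique K\"ahler potential $w$ with
\[
(\omega_A+dd^cw)^n=e^{(w-h/\delta)/\delta^2}\omega_A^n .
\]
Looking at a minimum of $w$, we find $w\geq0$. Looking at a maximum of $w-h/\delta$, we find that the density on the right is everywhere at most $C_A\delta^{-n}$. In particular $w\leq\delta$ on $X(\R)$. Since $X(\R)$ is non-pluripolar, $w\leq C_A$.

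In a real holomorphic chart $x+iy$, the function $w+C_A|y|^2$ is plurisubharmonic. Restrict it to the half-discs $\zeta\mapsto x+\zeta y/|y|$, $\operatorname{Im}\zeta>0$, of a fixed radius. The harmonic measure of the curved side, seen from $i|y|$, is $O(|y|)$. Thus $w\leq\delta+C_A\varrho$. After enlarging $C_A$, it follows that $w-h/\delta\leq-\delta$ where $\varrho\geq C_A\delta$. There the density is at most $e^{-1/\delta}$.

By Tian's approximation theorem \cite{Tia}, there is $w'\geq0$, arbitrarily small in $C^2$, such that d) holds for $w_\delta:=(1-\epsilon)w+w'$. Then
\[
A_\delta=\tfrac\epsilon2A+(\tfrac\epsilon2A+w')+(1-\epsilon)(A+w)
\]
is a sum of nef divisors, and it is an $\epsilon$-approximant. Let $\mu_\delta$ be the restriction of $(1-\epsilon)^n(\omega_A+dd^cw)^n$ to $K_\CC\cap\{\varrho\leq C_A\delta\}$. The mass of $\omega_{A_\delta}^n-\mu_\delta$ on $K_\CC$ is at most $C(\epsilon+e^{-1/\delta})$. Together with Proposition \ref{prop_orth}, this gives c).
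\end{proof}

\section{Negativity of the intersection form}\label{sect_neg}

The purpose of this section is to turn the smallness of a measure into the negativity of a quadratic form, with constants independent of the model. Section \ref{sect_picone} proves an arithmetic form of Picone's classical inequality, which is then iterated in Section \ref{sect_iter}.

\subsection{A Picone inequality}\label{sect_picone}

\begin{lem}\label{lem_picone}
Let $N,G$ be boundary divisors with $G\geq B$, and let $\Pi$ be a product of $n-1$ nef boundary divisors. Then, with $N^2/G$ understood as a function on $S$,
\[
N^2\cdot\Pi\leq\int_S\frac{N^2}G\,d\mu_{G\cdot\Pi}.
\]
\end{lem}

\begin{proof}
The function $u=N/G$ is bounded on $S$. Let $t$ run through a fine finite set of rational numbers approximating its range. Put $D_t:=2tN-t^2G$ and $\Phi:=\max_\beta D_t$. We claim that
\begin{equation}\label{eq_kato2}
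\mu_{\Phi\cdot\Pi}\geq\sum_tp_t\,\mu_{D_t\cdot\Pi}.
\end{equation}
On $U(\CC)$, the weights $p_t$ are those of (\ref{eq_kato}), which gives the claim there. On a boundary component $Z$, we give the weight $1$ to one index $t$ for which the multiplicity of $D_t$ is maximal. Then $\Phi-D_t\geq0$ does not contain $Z$, so $(\Phi-D_t)\cdot\Pi\cdot Z\geq0$. This proves (\ref{eq_kato2}).

Integrate $G$ against (\ref{eq_kato2}). By the symmetry of (\ref{eq_pair}),
\[
\int\Phi\,d\mu_{G\cdot\Pi}\geq2\int\Big(\sum tp_t\Big)G\,d\mu_{N\cdot\Pi}-\int\Big(\sum t^2p_t\Big)G\,d\mu_{G\cdot\Pi}.
\]
These integrals only involve the original set $S$. We have $D_t/G=u^2-(u-t)^2$ and $g_G\geq1$. Let $\beta\to\infty$, and then let the mesh tend to zero. The functions $\Phi/G$, $\sum tp_t$ and $\sum t^2p_t$ tend uniformly to $u^2$, $u$ and $u^2$, and the lemma follows.
\end{proof}

\subsection{The main estimate}\label{sect_iter}

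\begin{prop}\label{prop_neg}
There are $\eta\in\Q_{>0}$ and $\epsilon_0,c,C>0$, depending only on $\cX_0$, $B$ and $C_0$, with the following property. Let $A$ be nef and satisfy (\ref{eq_comp}), and put $L:=A+\eta B$. Let $0\leq\mu'\leq\mu_{A^n}$ be a measure with $\int B\,d(\mu_{A^n}-\mu')\leq\epsilon_0$. Then every boundary divisor $N\geq0$ satisfies
\begin{equation}\label{eq_neg}
N^2\cdot L^{n-1}\leq-c\,(N\cdot L^n)^2+C\Big(\int N\,d\mu'\Big)^2 .
\end{equation}
\end{prop}

\begin{proof}
We first prove an estimate which does not involve $\eta$. Put
\[
\mu_j:=\mu_{A^{n-j}\cdot B^j},\quad d_j:=\int N\,d\mu_j,\quad m_j:=\int\frac{N^2}B\,d\mu_j,\quad q_j:=N^2\cdot A^{n-1-j}\cdot B^j .
\]
Apply Lemma \ref{lem_picone} with $\Pi=A^{n-1-j}\cdot B^j$ and $G=(C_0+1)B-A$. Since $G$ is comparable to $B$ and $\mu_{G\cdot\Pi}=(C_0+1)\mu_{j+1}-\mu_j$, we get
\begin{equation}\label{eq_chain}
q_j\leq Cm_{j+1}-cm_j,\qquad0\leq j\leq n-1.
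\end{equation}

Next we claim that
\begin{equation}\label{eq_base}
q_{n-1}\leq Cd_n^2-cm_n .
\end{equation}
If $d_n=0$, then $m_n=0$ and this follows from (\ref{eq_hodge}). Otherwise, the open set $\{g_N<Cd_n\}$ has at least three quarters of the volume of $(X_0,\omega_B)$. Choose a smooth conjugation-invariant function $h$ of mean zero, with $|h|\leq2$, which equals $-2$ outside this set. Solve $dd^c\psi\wedge\omega_B^{n-1}=h\,\omega_B^n$ with $0\leq\psi\leq C$, and apply Lemma \ref{lem_picone} with $G=B+\psi$ and $\Pi=B^{n-1}$. On $U(\CC)$ we have $\mu_{G\cdot\Pi}=(1+h)\omega_B^n$. The only boundary components charged by $\mu_{G\cdot\Pi}$ or $\mu_n$ are those of $\cX_0$. Their masses are bounded, and the multiplicities of $N$ along them are at most $Cd_n$. This gives (\ref{eq_base}).

By (\ref{eq_hodge}) we also have $q_j\leq Cd_{j+1}^2$.

Now let $\eta\leq1$, and write $Q(D,D'):=D\cdot D'\cdot L^{n-1}$. The numbers $Q(L,L)$, $Q(B,L)$ and $Q(B,B)$ lie between $c$ and $C$. If $Q(N,L)=0$, then (\ref{eq_neg}) follows from (\ref{eq_hodge}). Otherwise, by homogeneity, we may assume $Q(N,B)+Q(N,L)=1$. Then $Q(N,N)\leq C$ by (\ref{eq_hodge}). So it is enough to prove $Q(N,N)\leq-c$ under the assumptions
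\[
\int N\,d\mu'\leq\eta,\qquad Q(N,N)\geq-1 .
\]

From $Q(N,B)\leq1$ we get $d_{j+1}\leq\eta^{-j}$, hence $q_j\leq C_\eta$. Since $Q(N,N)=\sum\binom{n-1}j\eta^jq_j\geq-1$, we get $|q_j|\leq C_\eta$. Now (\ref{eq_chain}) and (\ref{eq_base}) give $m_0\leq C_\eta$. By Cauchy--Schwarz, if $\epsilon_0$ is small in terms of $\eta$,
\[
d_0\leq\eta+(m_0\epsilon_0)^{1/2}\leq2\eta .
\]
As $L^n=A^n+\eta B\sum_{i<n}A^i\cdot L^{n-1-i}$, we deduce that $Q(N,L)\leq(n+2)\eta$. Thus $Q(N,B)\geq1-(n+2)\eta$.

The form $-Q$ is semipositive on the orthogonal complement of $L$. Cauchy--Schwarz for the projections of $N$ and $B$ to this complement gives
\[
(1-C\eta)^2\leq C\big(C\eta^2-Q(N,N)\big),
\]
with $C$ independent of $\eta$. It remains to fix $\eta$ small enough.
\end{proof}

We now fix this $\eta$. We then fix $\epsilon$ so small that the bound in Proposition \ref{prop_conc}c) is at most $\epsilon_0$, and we fix $\cX$ and $A$ as in that proposition. We put
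\[
L_0:=A+\eta B,\qquad L:=A_\delta+\eta B,\qquad\omega:=\omega_L .
\]
So (\ref{eq_neg}) holds for $L$, with $\mu'=\mu_\delta$. The parameter $\delta$ will be chosen at the very end.

\section{Real curves close to a nodal curve}\label{sect_curves}

This section is purely analytic. In the spirit of Harnack's method of small perturbations, we smooth a complete intersection of products of many sections. The sections are chosen in Section \ref{sect_random}, and the resulting curves are described in Section \ref{sect_shape}. In Section \ref{sect_limit} we show that functions of bounded energy on these curves converge to functions on $X$.

\subsection{Random arrangements of hypersurfaces}\label{sect_random}

Fix $k_\R$ such that $\frac12k_\R L$ is very ample on $X$ and $k_\R L$ generates the $1$-jets at any two distinct points. Let $\bP_\R$ be the open set of non-zero real sections of $k_\R L$ without zeros on $X(\R)\setminus U(\R)$. For a tuple $I=(\ell_1,\dots,\ell_{n-1})$ of sections, $\Lambda_I$ denotes their common zero set.

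A \textit{patch} consists of an open ball $\mathbf B\Subset\bP_\R^{n-1}$ and a smooth family of holomorphic embeddings $\gamma_I$, $I\in\mathbf B$, of a square $\{\xi+i\upsilon:|\xi|,|\upsilon|<t_0\}$ into $\Lambda_I$. We require that they commute with conjugation and send the real segment into a compact subset of the interior of $K_2$.

\begin{lem}\label{lem_patch}
There are a probability measure $\nu_\R$ on $\bP_\R$ with smooth compactly supported density and finitely many patches such that, for all small $t$ and all measurable $f\geq0$,
\begin{equation}\label{eq_patch}
\int_{K_\CC\cap\{\varrho\leq t\}}f\,\omega_A^n\leq Ct^{n-1}\sum_{\rm patches}\int_{\mathbf B}\int_{|\upsilon|<Ct}f\circ\gamma_I\;d\xi\,d\upsilon\,d\nu_\R^{n-1}(I).
\end{equation}
\end{lem}

\begin{proof}
Let $x_0\in K_1$, and let $\theta_0$ be a real tangent direction at $x_0$. Choose real sections $\ell_1,\dots,\ell_{n-1}$ vanishing at $x_0$, with independent differentials annihilating $\theta_0$. Add to them a large multiple of a sum of squares whose only real zero is $x_0$. They then belong to $\bP_\R$. The implicit function theorem gives a patch around this tuple.

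In a real chart, write $\gamma_I(\xi+i\upsilon)=x+i\upsilon w$, with $x,w$ smooth and real. Consider the map
\[
(I,\xi,\upsilon)\mapsto(x,w/|w|,\upsilon|w|)\in\R^n\times S^{n-1}\times\R .
\]
It is a submersion along $\upsilon=0$, because the $1$-jets of the $\ell_j$ can be varied freely. Its target is the space of polar coordinates for $x+iy$, and the product measure there is $|y|^{1-n}dx\,dy$. So the image of $d\xi\,d\upsilon\,dI$ dominates $c|y|^{1-n}dx\,dy$ for $(x,y/|y|)$ near $(x_0,\theta_0)$ and $|y|$ small. Moreover, $|\upsilon|$ is comparable to $|y|$.

By compactness of the sphere bundle over $K_1$, finitely many such regions cover $K_\CC\cap\{0<\varrho\leq t\}$ for small $t$. Take $\nu_\R$ such that $\nu_\R^{n-1}$ has positive density on the closures of the corresponding balls.
\end{proof}

Let $V$ be obtained from $L_0$ by adding the function $k_\R^{-1}\int\log|\ell|_{L_0}\,d\nu_\R(\ell)$. Rescaling the sections, we make this function non-negative. Neither $\nu_\R$ nor $V$ depends on $\delta$. Let $\Sigma\subset U(\R)$ be the compact set of real zeros of the sections in the support of $\nu_\R$.

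Let $k_\CC L$ be the multiple from Proposition \ref{prop_conc}d). From now on, $|\ell|$ is the pointwise norm for the metric of $L$. Let $\bP_\CC$ be a sphere in $H^0(X_\CC,k_\CC L)$, with its uniform probability measure $\nu_\CC$. The function $\int\log|\ell|\,d\nu_\CC$ is constant on $X$, and we choose the radius so that it vanishes. For a small rational $\vartheta>0$, put
\[
\bP:=\bP_\CC\sqcup\bP_\R,\qquad\nu:=\frac1{k_\CC}\nu_\CC+\frac\vartheta{k_\R}\nu_\R,\qquad L':=L+\vartheta V .
\]
Let $k_\ell\in\{k_\CC,k_\R\}$ be the degree of $\ell\in\bP$, and let $\|\cdot\|$ be the pointwise norm for $L'$. In the rest of this section, constants may depend on $\delta$ and $\vartheta$ unless we say otherwise.

For a smooth function $\phi$ on $\bP$, put
\[
\psi_\phi:=\int\phi(\ell)\log|\ell|\,d\nu,\qquad\omega_\phi:=\int\phi(\ell)\,[\ell=0]\,d\nu .
\]
We have $\nu\{\ell:|\ell(x)|\leq t\}\leq Ct$ uniformly in $x$, so $\psi_\phi$ is continuous. At a non-real point $x$, the evaluation $\ell\mapsto\ell(x)$ is a submersion onto $\CC$ also on $\bP_\R$. Hence $\psi_\phi$ and $\omega_\phi$ are smooth outside $\Sigma$. For $\phi=1$ we get the curvature current $\omega'=\omega+\vartheta\omega_V$ of $L'$.

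Let $M$ tend to infinity through sufficiently divisible integers. We draw independently $n+1$ families $\cA_0,\dots,\cA_n$. Each consists of $M/(2k_\CC)$ independent sections of law $\nu_\CC$, their complex conjugates, and $\vartheta M/k_\R$ independent sections of law $\nu_\R$. Fix a countable set $\mathcal F\ni1$ of smooth functions which is uniformly dense in the continuous functions on the support of $\nu$.

\begin{lem}\label{lem_random}
There are $a\geq n$ and, for each large $M$, a choice of the families with the following properties.
\begin{enumerate}
\item[a)] At each point of $X(\CC)$, at most $n$ members $\ell_1,\dots,\ell_p$ of $\bigcup\cA_j$ have norm at most $M^{-a}$, and they satisfy $|\nabla\ell_1\wedge\dots\wedge\nabla\ell_p|\geq M^{-a}$.
\item[b)] The measures $M^{-1}\sum_{\ell\in\cA_j}\delta_\ell$ tend weakly to $\nu$. Put $\lambda_\ell:=\log\max(|\ell|,M^{-20a})$. For $\phi\in\mathcal F$ and $M$ large in terms of $\phi$,
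\[
\sup_X\Big|M^{-1}\sum_{\ell\in\cA_j}\phi(\ell)\lambda_\ell-\psi_\phi\Big|\leq M^{-1/3}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
For $p\leq n+1$, put
\[
\Delta:=\min_X\Big(\sum_{i\leq p}|\ell_i|+|\nabla\ell_1\wedge\dots\wedge\nabla\ell_p|\Big).
\]
This is a continuous semialgebraic function of the sections. By Bertini's theorem it is almost surely non-zero. This is true also when some of the $\ell_i$ are real or conjugate to each other, since such tuples are Zariski dense. \L ojasiewicz's inequality gives $\operatorname{Prob}(\Delta\leq t)\leq Ct^c$. There are $O(M^{n+1})$ tuples, so for $a$ large, a) holds with probability tending to $1$.

The functions $\lambda_\ell$ are $O(\log M)$ and have Lipschitz constant $O(M^{20a})$. The expectation of the sum in b) is $\psi_\phi+O(M^{-20a})$. Apply Hoeffding's inequality on a net of polynomial size, treating a conjugate pair as one summand. This gives the estimate for each $\phi$ with probability tending to $1$. The law of large numbers and a diagonal argument finish the proof.
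\end{proof}

The products $\sigma_j:=\prod_{\ell\in\cA_j}\ell$ are real sections of $ML'$. Since $\log\|\sigma_j\|=\sum\log|\ell|-M\psi_1$, we have
\begin{equation}\label{eq_sigma}
\Big|\log\|\sigma_j\|-\sum_{\ell\in\cA_j}\log\min\big(M^{20a}|\ell|,1\big)\Big|\leq M^{2/3}.
\end{equation}
The positive current $\omega_\ell:=k_\ell\omega+dd^c\lambda_\ell$ is supported in $\{|\ell|\leq M^{-20a}\}$.

\subsection{The shape of the perturbed curves}\label{sect_shape}

Put $\tau:=\exp(-M^{3/4})$. A tuple $s=(s_1,\dots,s_{n-1})$ of real sections of $ML'$ is \textit{admissible} if
\begin{equation}\label{eq_adm}
\sup_X\|s_j-\sigma_j+\tau\sigma_0\|\leq\tau^3\qquad\text{for all }j .
\end{equation}
Let $Y$ be its zero set. By (\ref{eq_sigma}) and Lemma \ref{lem_random}a),
\begin{equation}\label{eq_near}
\|s_j(x)\|\leq\tau^{1/2}\quad\Longrightarrow\quad|\ell(x)|\leq\tau^{1/(3n)}\ \text{ for some }\ell\in\cA_j .
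\end{equation}

From now on $I$ runs through $\cA_1\times\dots\times\cA_{n-1}$. The curves $\Lambda_I$ are smooth, connected and of bounded degree. By Lemma \ref{lem_random}a), distinct curves $\Lambda_I$ and $\Lambda_{I'}$ meet exactly when $I'$ is obtained from $I$ by changing one entry to some $\ell'$. We then write $I\sim I'$, and we call the points of $\Lambda_I\cap\Lambda_{I'}=\Lambda_I\cap\{\ell'=0\}$ \textit{nodes}. There are $O(M^n)$ nodes. Put $r:=M^{-10a}$.

\begin{lem}\label{lem_shape}
For $M$ large, $Y$ is a smooth curve covered by pieces of two kinds.
\begin{enumerate}
\item[a)] Over each $\Lambda_I$ with the discs of radius $r/4$ around its nodes removed, there is a normal graph which is $\tau^{1/4}$-small in $C^1$. If $\Lambda_I$ is real, this graph has real points over the real points of $\Lambda_I$.
\item[b)] At each node there is a neck $\{zw=t:|z|,|w|\leq2r\}$, with $\tau^2\leq|t|\leq\tau^{1/2}$. The chart $(z,w)$ is uniformly Lipschitz as a map to $X$, and it is almost isometric on both ends of the neck.
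\end{enumerate}
\end{lem}

\begin{proof}
By (\ref{eq_near}), Lemma \ref{lem_random}a) and the inverse function theorem, $Y$ lies within distance $\tau^{1/(4n)}$ of $\bigcup\Lambda_I$.

Consider a point of $\Lambda_I$ at distance at least $r/4$ from its nodes. There the members of $\cA_1,\dots,\cA_{n-1}$ not in $I$ have norm at least $M^{-12a}$, since otherwise there would be a node nearby. By (\ref{eq_sigma}), on the ball of radius $M^{-13a}$ the equations of $Y$ read $\ell_j=t_j$ in a local frame, with $t_j$ holomorphic and $|t_j|\leq\tau^{1/2}$. The implicit function theorem gives the graph. By uniqueness, it is invariant under conjugation if $\Lambda_I$ is.

At a node, $n$ members vanish, among them two members $\ell,\ell'$ of the same family. They are coordinates on the ball of radius $M^{-2a}$. On this ball all other members, including those of $\cA_0$, have norm at least $M^{-a}/2$. As before, $n-2$ of the equations define a surface, on which $\ell,\ell'$ are coordinates. By (\ref{eq_sigma}) and (\ref{eq_adm}), the last equation reads $\ell\ell'=t(\ell,\ell')$ with $\log|t|=\log\tau+O(M^{2/3})$. Hence $|d\log t|\leq M^{3a+1}$ near the origin. Replace $\ell'$ by $\ell'\,t(0)/t$, and rescale both coordinates so that their vector fields have length one at the origin. This gives b).
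\end{proof}

Let $Y_i$ be the cycle $\{s_1=\dots=s_i=0\}$, with $Y_0=X$. It has dimension $n-i$, because $L$ is ample and $Y$ is a curve.

\begin{lem}\label{lem_log}
For $1\leq i\leq n-1$, we have $\int_{Y_{i-1}}\big|\log\|s_i\|\big|\;\omega'^{\,n-i+1}=o(M^i)$, uniformly in $s$.
\end{lem}

\begin{proof}
Put $v:=\max(\log\|s_i\|,\frac12\log\tau)-\log\|s_i\|\geq0$. Then $|\log\|s_i\||\leq v+M^{3/4}$, and $Y_{i-1}$ has degree $O(M^{i-1})$. So it suffices to bound the integral of $v$.

Put $\Theta_j:=M^{-1}\sum_{\ell\in\cA_j}\omega_\ell$. By Lemma \ref{lem_random}b), $\Theta_j=\omega'+dd^c\chi_j$ with $\chi_j$ continuous and $|\chi_j|\leq M^{-1/3}$. We have
\[
\int_{Y_{i-1}}v\;\Theta_0\wedge\Theta_{i+1}\wedge\dots\wedge\Theta_n=0 .
\]
Indeed, by (\ref{eq_near}), at a point of the support each of the $n+1$ families would have a member of norm less than $M^{-a}$.

Replace the $\Theta_j$ by $\omega'$ one at a time, integrating by parts. The current $dd^cv$ is a difference of two closed positive currents in the class of $M\omega'$. So each step costs $O(M^{-1/3}M^i)$.
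\end{proof}

\subsection{Limits of functions of bounded energy}\label{sect_limit}

For a continuous function $u$ of finite energy on $Y(\CC)$, put $\cE(u):=M^{1-n}\Dir(u)$.

\begin{thm}\label{thm_limit}
Consider a sequence of admissible tuples with $M\to\infty$, and continuous functions $u_M$ of finite energy on the curves $Y(\CC)$ which vanish on $Y(\R)\cap K_2$.
\begin{enumerate}
\item[a)] For each smooth $2$-form $\alpha$ on $X$, $\;|M^{1-n}\int_Yu_M\alpha|\leq C_\alpha\,\cE(u_M)^{1/2}$.
\item[b)] Suppose that $\cE(u_M)$ is bounded. There are a subsequence, a function $u\in H^1(X(\CC))$ and a number $\cE_\R\geq0$ such that
\begin{align}
&M^{1-n}\int_Yu_M\alpha\to\int_Xu\,\alpha\wedge\omega'^{\,n-1}\quad\text{if $\alpha$ vanishes near }\Sigma,\label{eq_l1}\\
&\int_Xdu\wedge d^cu\wedge\omega^{n-1}+\cE_\R\leq\liminf\cE(u_M),\label{eq_l2}\\
&\int_{K_\CC\cap\{\varrho\leq t\}}u^2\,\omega_A^n\leq C_1\vartheta^{1-n}t^{n+1}\cE_\R\quad\text{for }t\leq1/C_1.\label{eq_l3}
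\end{align}
The constant $C_1$ does not depend on $\delta$ or $\vartheta$.
\end{enumerate}
\end{thm}

\begin{proof}
\textit{Step 1: transfer to the nodal curve.} Using Lemma \ref{lem_shape}a), transplant $u_M$ to each $\Lambda_I$ outside the discs of radius $r/2$ around the nodes. On each such disc, use instead the constant given by the mean value over the surrounding annulus of radii $r/2$ and $r$. Interpolate on this annulus by a cut-off function. Call the result $u_I$. By the Poincar\'e inequality on the annulus, $\Dir(u_I)$ is at most an absolute constant times the energy of $u_M$ on the corresponding graph.

The necks are conformal to cylinders of length $O(M^{3/4})$. Hence
\begin{equation}\label{eq_neck}
\sum_I\Dir(u_I)\leq C\Dir(u_M),\qquad\sum_{{\rm nodes}\ y}|u_I(y)-u_{I'}(y)|^2\leq CM^{3/4}\Dir(u_M).
\end{equation}
For the same reason, the integral of $u_M^2\omega$ over the neck at $y$ is at most $Cr^2u_I(y)^2$ plus $Cr^2M$ times the energy on the neck. Moreover, $r^2\sum_yu_I(y)^2\leq C\|u_I\|_{L^2}^2$, and the necks have total area $O(M^nr^2)$. By Cauchy--Schwarz,
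\begin{equation}\label{eq_transfer}
M^{1-n}\Big|\int_Yu_M\alpha-\sum_I\int_{\Lambda_I}u_I\alpha\Big|\leq o(1)\Big(\cE(u_M)+M^{1-n}\sum_I\|u_I\|_{L^2}^2\Big)^{1/2}.
\end{equation}

\textit{Step 2: a uniform Poincar\'e inequality.} We prove that
\begin{equation}\label{eq_poinc}
M^{1-n}\sum_I\|u_I\|_{L^2}^2\leq C\,\cE(u_M).
\end{equation}
Together with (\ref{eq_transfer}), this gives a).

Fix $I$, and consider the Gram matrix of the functions $\lambda_\ell$, $\ell\in\cA_j$, for the Dirichlet form of $\Lambda_I$. Its entries are $-\int_{\Lambda_I}\lambda_{\ell'}(\omega_\ell-k_\ell\omega)$. The $\lambda_\ell$ are bounded above, so Lemma \ref{lem_random}b) gives $\sum_{\ell'}|\lambda_{\ell'}|\leq CM$ on $X$. Thus the absolute row sums of the matrix, and hence its norm, are $O(M)$. It follows that
\begin{equation}\label{eq_bessel}
\sum_{\ell'\in\cA_j}\Big|\int_{\Lambda_I}|u_I|\,(\omega_{\ell'}-k_{\ell'}\omega)\Big|^2\leq CM\Dir(u_I).
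\end{equation}

If $\ell'$ is not an entry of $I$, the measure $\omega_{\ell'}|_{\Lambda_I}$ is supported in the discs of radius $r/4$ around the points of $\Lambda_I\cap\{\ell'=0\}$. It has mass one in each of them, and $u_I$ is constant there. Let $a_I$ be the mean value of $|u_I|$ on $\Lambda_I$. Then (\ref{eq_bessel}) compares $a_I$ with the averages of $|u_I|$ over the sets $\Lambda_I\cap\Lambda_{I'}$. Combining this with (\ref{eq_neck}), we get
\[
M^{-n}\sum_{I\sim I'}(a_I-a_{I'})^2\leq C\,\cE(u_M).
\]
By the Efron--Stein inequality on the product set $\cA_1\times\dots\times\cA_{n-1}$, the variance of $a_I$ is at most $C\cE(u_M)$.

A positive proportion of the $I$ lie in a fixed compact subset of a patch, consisting of smooth complete intersections. For them, $u_I$ vanishes on the real segment of the patch, outside a set of length $O(Mr)$. The Poincar\'e and trace inequalities on this compact family of curves give $a_I^2\leq C\Dir(u_I)$ for such $I$. With the variance bound, this yields $M^{1-n}\sum_Ia_I^2\leq C\cE(u_M)$.

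Finally, embed $X$ isometrically in a Euclidean space. All the curves $\Lambda_I$ have bounded area and bounded mean curvature there. The Michael--Simon inequality \cite{MS} gives $\|u_I\|_{L^2}\leq C\int_{\Lambda_I}(|du_I|+|u_I|)\,\omega$, with $C$ independent of $I$. This proves (\ref{eq_poinc}).

\textit{Step 3: the limit is a function on $X$.} Let $\cE(u_M)$ be bounded. On $\bP^{n-1}\times X$, the measures $M^{1-n}\sum_I\delta_I\otimes\omega|_{\Lambda_I}$ tend weakly to
\[
\mathbf m:=\int\delta_I\otimes\omega|_{\Lambda_I}\,d\nu^{n-1}(I),
\]
since the curves vary smoothly over an open set of tuples of full measure. By (\ref{eq_poinc}), along a subsequence the measures $M^{1-n}\sum_I\delta_I\otimes u_I\,\omega|_{\Lambda_I}$ tend to $\hat u\,\mathbf m$, for some $\hat u\in L^2(\mathbf m)$. We show that $\hat u(I;y)$ does not depend on $I$.

Fix $j$, functions $\phi_1,\dots,\phi_{n-1},\phi\in\mathcal F$, and a smooth function $f$ supported outside $X(\R)$. Write $\Phi(I):=\prod\phi_i(\ell_i)$, and consider
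\[
J_M:=M^{-n}\sum_I\ \sum_{\ell'\in\cA_j\setminus\{\ell_j\}}\Phi(I)\phi(\ell')\sum_{y\in\Lambda_I\cap\{\ell'=0\}}f(y)u_I(y).
\]
Up to an error $o(1)$, we may replace the last sum by $\int_{\Lambda_I}fu_I\,\omega_{\ell'}$ and include the term $\ell'=\ell_j$. Here we use (\ref{eq_poinc}) and $r^2\sum_yu_I(y)^2\leq C\|u_I\|^2_{L^2}$.

By Lemma \ref{lem_random}b),
\[
M^{-1}\sum_{\ell'\in\cA_j}\phi(\ell')\omega_{\ell'}=\omega_\phi+dd^c\chi+o(1)\,\omega,\qquad|\chi|\leq M^{-1/3}.
\]
On each $\Lambda_I$ the measure $dd^c\chi$ has bounded mass, so $\chi$ has energy $O(M^{-1/3})$ there. Therefore
\[
J_M=M^{1-n}\sum_I\Phi(I)\int_{\Lambda_I}fu_I\,\omega_\phi+o(1)\ \longrightarrow\ \int\Phi(I)\phi(\ell')f(y)\,\hat u(I;y)\,d\mathbf n .
\]
Here $\mathbf n$ is $\nu^n(dI,d\ell')$ times the counting measure on $\Lambda_I\cap\{\ell'=0\}$.

By (\ref{eq_neck}) and Cauchy--Schwarz, replacing $u_I(y)$ by $u_{I'}(y)$ changes $J_M$ by $O(M^{-1/8})$. Repeating the computation with the roles of $\ell_j$ and $\ell'$ exchanged, we conclude that
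\begin{equation}\label{eq_exch}
\hat u(I;y)=\hat u(I';y)\qquad\mathbf n\text{-almost everywhere over }X(\CC)\setminus X(\R).
\end{equation}

For non-real $y$, let $\nu_y$ be the slice of $\nu$ along $\{\ell:\ell(y)=0\}$. By the coarea formula, $\mathbf m$ and $\mathbf n$ have densities proportional to $|\nabla\ell_1\wedge\dots\wedge\nabla\ell_{n-1}|^2$ and $|\nabla\ell_1\wedge\dots\wedge\nabla\ell_{n-1}\wedge\nabla\ell'|^2$ with respect to $\nu_y^{n-1}\otimes\omega^n$ and $\nu_y^n\otimes\omega^n$. These densities are positive almost everywhere, by the choice of $k_\R$ and $k_\CC$. So (\ref{eq_exch}) for all $j$ and Fubini's theorem give $\hat u(I;y)=u(y)$ for a function $u$ on $X$.

We have $\int[\Lambda_I]\,d\nu^{n-1}=\omega'^{\,n-1}$, and the same integral over $\bP_\CC^{n-1}$ equals $\omega^{n-1}$. Hence $u\in L^2(X)$, and (\ref{eq_l1}) follows from (\ref{eq_transfer}).

\textit{Step 4: the energy.} Consider the contributions to $\cE(u_M)$ of the graphs over the curves $\Lambda_I$ with $I\in\bP_\CC^{n-1}$ and with $I\in\bP_\R^{n-1}$. Passing to a subsequence, let $\cE_\CC$ and $\cE_\R$ be their limits.

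For smooth $f$, we have $du_I\wedge d^cu_I\geq2\,du_I\wedge d^cf-df\wedge d^cf$. Integrate this outside the disc of radius $r$ around each node, and sum over $I\in\bP_\CC^{n-1}$. On the right-hand side, the discs contribute $o(M^{n-1})$ by (\ref{eq_neck}). Integration by parts gives
\[
\cE_\CC\geq\int_X(-2u\,dd^cf-df\wedge d^cf)\wedge\omega^{n-1}.
\]
Taking the supremum over $f$ shows that $u\in H^1$ and proves (\ref{eq_l2}).

Now let $I$ lie in a patch. For $\xi$ outside a set of length $o(1)$, the function $u_I\circ\gamma_I$ vanishes at $\xi$, and then
\[
\int_{|\upsilon|<t}(u_I\circ\gamma_I)^2\,d\upsilon\leq t^2\int|\partial_\upsilon(u_I\circ\gamma_I)|^2\,d\upsilon .
\]
By (\ref{eq_poinc}), discarding the exceptional $\xi$ does not change the weak limit. Lower semicontinuity of the $L^2$-norm and conformal invariance of the energy give
\[
\Big(\frac\vartheta{k_\R}\Big)^{n-1}\int_{\mathbf B}\int_{|\upsilon|<t}(u\circ\gamma_I)^2\,d\xi\,d\upsilon\,d\nu_\R^{n-1}\leq Ct^2\cE_\R,
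\]
with an absolute constant $C$. Together with (\ref{eq_patch}), this is (\ref{eq_l3}).
\end{proof}

Lemmas \ref{lem_random}b) and \ref{lem_shape} also show that
\begin{equation}\label{eq_equi}
M^{1-n}[Y]\to\omega'^{\,n-1}.
\end{equation}
In particular, for $M$ large, $Y$ is not contained in a given hypersurface.

\section{Arithmetic curves and totally real points}\label{sect_proof}

We complete here the proof of Theorem \ref{thm_main}. Section \ref{sect_rumely} recalls Rumely's theorem. In Section \ref{sect_arith} we construct admissible tuples over a totally real field, and in Section \ref{sect_end} we show that Rumely's theorem applies to the curves which they define.

\subsection{Rumely's theorem}\label{sect_rumely}

Let $F$ be a totally real number field, and let $Y\subset X_F$ be a smooth geometrically connected curve meeting $U$. Put $\mathfrak X:=(Y\setminus U)(\overline F)$. At each real place $v$, let $E_v\subset(Y\cap U)(F_v)$ be a non-empty finite union of non-degenerate compact arcs. At each finite place, let $E_v$ be the set of points of $Y(\CC_v)$ at which all $|b_i|_v\leq1$. Assume that these sets are non-empty. They are affinoid, and they are $\mathfrak X$-trivial in the sense of \cite{Rum} for almost all $v$.

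The \textit{Green matrix} $\Gamma$ is a symmetric Galois-invariant matrix indexed by $\mathfrak X$. Its off-diagonal entries are the weighted sums over $v$ of the Green functions $G_v(x,x';E_v)\geq0$, and its diagonal entries are the corresponding sums of Robin constants. The Cantor capacity exceeds $1$ exactly when $\Gamma$ is negative definite.

\begin{thm}[{Rumely \cite[Theorem 0.3]{Rum}}]\label{thm_rumely}
If $\Gamma$ is negative definite, then infinitely many points of $Y(\overline F)$ have all their conjugates over $F$ in $E_v$, for every place $v$.
\end{thm}

We use the interpretation of $\Gamma$ in Arakelov theory, cf. \cite{Aut}. Let $\cY$ be a regular projective model of $Y$ mapping to $\cX$. For a Galois-invariant vector $\mathbf a\geq0$, the functions $\sum a_xG_v(\cdot,x;E_v)$ define an effective arithmetic $\R$-divisor $N_{\mathbf a}$ on $\cY$, supported over the boundary. Its horizontal part is $\sum a_xx$. Its vertical part is determined by the condition that $N_{\mathbf a}$ has degree zero on the vertical curves over the boundary. Its archimedean Green functions vanish on $E_v$ and are harmonic elsewhere; apart from their poles, they are continuous and of finite energy. So $N_{\mathbf a}^2$ is the height of the horizontal part, which is a positive multiple of $\mathbf a^t\Gamma\mathbf a$.

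If $\Gamma$ is not negative definite, the Perron--Frobenius theorem and averaging over the Galois group give such a vector $\mathbf a\neq0$ with $N_{\mathbf a}^2\geq0$.

\subsection{Admissible tuples over a totally real field}\label{sect_arith}

Let $D_j$ be the boundary components of $\cX$. They need not be $\Q$-Cartier, so we use Mumford's numerical pull-back in codimension two.

\begin{lem}\label{lem_mumford}
There are a model $\pi:\cX'\to\cX$ with generic fiber $X$, a vertical closed subset $Z\subset\cX$ of codimension at least $3$, and effective $\Q$-Cartier divisors $D_j'$ supported on the boundary of $\cX'$ with $\pi_*D_j'=D_j$, such that the following holds. Over $\cX\setminus Z$, the fibers of $\pi$ have dimension at most one, and the $D_j'$ have degree zero on all curves in these fibers.
\end{lem}

\begin{proof}
The non-regular locus of $\cX$ is vertical and has finitely many points of codimension two. At those in the boundary, resolve the two-dimensional local rings by normalized blow-ups \cite{Lip}. Perform the same blow-ups on $\cX$, along the closures of the centers.

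The intersection matrices of the exceptional curves of these resolutions are negative definite. So we can add to the strict transform of $D_j$ an effective exceptional $\Q$-divisor which makes its degree on these curves zero. This divisor is $\Q$-Cartier outside the preimage of a vertical closed set of codimension at least $3$. Blowing up the ideal of a multiple makes it $\Q$-Cartier everywhere. The stated properties of the fibers hold over the points of codimension at most two, hence outside a suitable $Z$ by constructibility.
\end{proof}

Let $F_0$ be a Galois number field over which the geometric components of the horizontal $D_j$ are defined. Let $\mathfrak S$ be a finite set of primes outside which $\cX$ is smooth, $\pi$ is an isomorphism, $F_0$ is unramified, and no $D_j$ is vertical. For large $M$, the divisor $ML'$ is very ample on $\cX$. We call a tuple of $n-1$ of its sections on a geometric fiber of $\cX$ \textit{good} if its zero scheme has the following properties.
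\begin{enumerate}
\item[(G1)] It has dimension one, and it meets the fibers of the horizontal $D_j$ in finite sets.
\item[(G2)] If the characteristic lies in $\mathfrak S$, it misses $Z$. It meets each reduced component of the fiber in an irreducible curve, generically transversally and in the smooth locus. It has only finitely many points at which $\cX$ is not regular, $\pi$ is not an isomorphism, or two components of the fiber meet.
\end{enumerate}

\begin{lem}\label{lem_arith}
For $M$ large, there are a totally real abelian field $F$, unramified at $\mathfrak S$, and a tuple $s\in H^0(\cX,ML')^{n-1}\otimes\mathcal O_F$ such that:
\begin{enumerate}
\item[a)] $s$ is admissible under every embedding of $F$;
\item[b)] the reduction of $s$ at every prime of $F$ is good;
\item[c)] the curve $Y$ meets $X\setminus U$ transversally at smooth points, and meets each horizontal $D_j$ in a single closed point over $F$.
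\end{enumerate}
\end{lem}

\begin{proof}
The divisor $L_0-\frac\eta2\one$ is ample, has K\"ahler curvature, and has positive height on all horizontal subvarieties. By Zhang's theorem \cite[Corollary 4.8]{Zha}, its large multiples have $\Z$-bases of sections of sup-norm less than one. Since $L'-(1+\vartheta)L_0$ is a non-negative function, $H^0(\cX,ML')^{n-1}$ has a basis $e_1,\dots,e_J$ of sup-norm at most $e^{-\eta M/2}$, with $J=O(M^n)$.

Write $(\sigma_j-\tau\sigma_0)_j=\sum t_ie_i$ with real $t_i$. Choose integers $a_i\neq\pm2$ with $|a_i-t_i|\leq2$, and consider the finite flat morphism
\[
\Psi:\mathbb G_m^J\to\mathbb A^J,\qquad\Psi(\zeta):=\sum(a_i+\zeta_i+\zeta_i^{-1})e_i .
\]
We take $s=\Psi(\zeta)$, where the $\zeta_i$ are roots of unity whose orders are primes outside $\mathfrak S$, and we let $F$ be the field generated by the $\zeta_i+\zeta_i^{-1}$. Then a) holds, because $4Je^{-\eta M/2}\leq\tau^3$.

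For c), let $D$ be a geometric component of a horizontal $D_j$. The variety $\{(x,s):x\in D,\ s(x)=0\}$ is a vector bundle over $D$. So it is geometrically irreducible, and it is generically finite over $\mathbb A^J$. Its branch divisor is a cone, so it contains none of the hyperplanes $\{t_i=a_i\pm2\}$. For each $l$, the Galois cover $\zeta\mapsto\Psi(\zeta^l)$ is branched only along these hyperplanes. Since affine space is simply connected, the two covers are linearly disjoint.

We can therefore apply Zannier's theorem \cite[Theorem 2.1]{Zan}: if a cover of $\mathbb G_m^J$ over $F_0$ remains geometrically irreducible after pull-back by all the maps $\zeta\mapsto\zeta^l$, then its fibers over the torsion points outside a finite union of proper torsion cosets are irreducible over the maximal cyclotomic extension of $F_0$. Thus $Y\cap D$ is a single orbit over $FF_0$, for $\zeta$ outside a hypersurface. The fields $F$ and $F_0$ have disjoint ramification, so they are linearly disjoint. Together with Bertini's theorem, this gives c) for $\zeta$ outside a hypersurface $H\subset\mathbb G_{m,\Q}^J$.

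For b), note that the failure of (G1) is a closed condition. It has codimension at least two in each fiber of $\mathbb A^J_\Z$, because vanishing on a variety of positive dimension imposes at least two conditions on a section of a very ample divisor. By Bertini's theorems, (G2) fails only inside proper closed subsets of finitely many fibers. So it suffices to choose $\zeta\notin H$ whose reductions all avoid a closed subset $\mathcal Z\subset\mathbb G_{m,\Z}^J$ of codimension at least two.

This is possible for any such $H$ and $\mathcal Z$, by induction on $J$; the case $J=0$ is empty. The points $y$ with $\{y\}\times\mathbb G_m\subset\mathcal Z$ form a closed subset of codimension at least two. Choose $\zeta'=(\zeta_1,\dots,\zeta_{J-1})$ with all reductions outside this subset. We can also arrange that $\zeta'$ is outside the projection of $\mathcal Z_\Q$ and that $\{\zeta'\}\times\mathbb G_m\not\subset H$. Then the pull-back of $\mathcal Z$ along $\zeta'$ is a finite set of closed points. A root of unity of large prime order avoids these points and $H$.
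\end{proof}

By (\ref{eq_super}), no prime is invertible in $R$. So each fiber of $\cX$ has a component outside the boundary. By (G1) and (G2), the sets $E_v$ at the finite places are then non-empty for our curve $Y$. The curve is geometrically connected, being a complete intersection of ample divisors. At the real places we choose $E_v$ with
\[
Y(F_v)\cap K_2\subset E_v\subset\Omega ;
\]
the left-hand side is non-empty by Lemma \ref{lem_shape}a).

We endow the horizontal $D_j'$ with non-negative Green functions vanishing near $\overline\Omega\cup K_\CC\cup\Sigma$, and the vertical ones with the Green function zero. These choices do not depend on $\delta$, $\vartheta$ or $M$.

\begin{lem}\label{lem_compare}
Suppose that the Green matrix of $Y$ is not negative definite. Then there are $N_0=\sum n_jD_j'$ with $n_j\geq0$ and $\sum n_j=1$, a real embedding of $F$, and a continuous conjugation-invariant function $u_M\geq-g_{N_0}$ of finite energy on $Y(\CC)$, vanishing on $Y(\R)\cap K_2$, such that, as $M\to\infty$,
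\begin{equation}\label{eq_compare}
N_0^2\cdot L'^{\,n-1}+2M^{1-n}\int_Yu_M\,\omega_{N_0}-\cE(u_M)\geq-o(1).
\end{equation}
\end{lem}

\begin{proof}
Take $\mathbf a\neq0$ with $N_{\mathbf a}^2\geq0$, and a regular model $\cY$ mapping to $\cX'$. We first list the components of $\cY$ over the boundary. There is one horizontal component for each horizontal $D_j$, by Lemma \ref{lem_arith}c). There are curves contracted in $\cX$, on which all $D_j'$ have degree zero. By (G1), any other component maps into a component $\Delta$ of $D_j\otimes\mathcal O_F$, for a vertical $D_j$.

Since $F$ is unramified at $\mathfrak S$, (G2) shows that $\Delta\cap\{s=0\}$ is irreducible, and that at its generic point the $s_i$ and an equation of $D_j$ form a regular system of parameters. So there is exactly one such component $Z_\Delta$ for each $\Delta$, and $D_j'$ has multiplicity one along it. The zero cycle of $s$ on the strict transform of $\Delta$ is $Z_\Delta$ plus contracted curves. The Galois group of $F$ permutes transitively the $\Delta$ over a given $D_j$. Hence the degree $D_l'\cdot Z_\Delta$ depends only on $l$ and $j$.

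For horizontal $D_j$, let $n_j$ be the corresponding multiplicity of $N_{\mathbf a}$. For vertical $D_j$, let $n_j$ be the average of its multiplicities along the $Z_\Delta$ over $D_j$. Rescale $\mathbf a$ so that $\sum n_j=1$. Then
\[
N_{\mathbf a}=N_0|_\cY+\Xi+(u_\iota)_\iota,
\]
where $\iota$ runs through the embeddings of $F$ and the $u_\iota$ are functions as in the statement. The divisor $\Xi$ is vertical, and its multiplicities along the $Z_\Delta$ over each $D_j$ sum to zero. Thus $N_0\cdot\Xi=0$. Also $\Xi^2\leq0$ by Zariski's lemma. Therefore
\[
0\leq N_{\mathbf a}^2\leq(N_0|_\cY)^2+\sum_\iota\Big(2\int_{Y^\iota}u_\iota\,\omega_{N_0}-\Dir(u_\iota)\Big).
\]

The zero scheme of $s$ in $\cX'\otimes\mathcal O_F$ has one-dimensional fibers, so its cycle is the closure of $Y$. The induction formula for arithmetic intersection numbers gives
\[
(N_0|_\cY)^2=\sum_\iota\Big(M^{n-1}N_0^2\cdot L'^{\,n-1}+\sum_{i=1}^{n-1}M^{n-1-i}\int_{Y_{i-1}^\iota}\log\|s_i^\iota\|\;\omega_{N_0}^2\wedge\omega'^{\,n-1-i}\Big).
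\]
By Lemma \ref{lem_log} and $\omega'\geq\omega$, the inner sum is $o(M^{n-1})$. So (\ref{eq_compare}) holds for at least one $\iota$.
\end{proof}

\subsection{The Green matrix is negative definite}\label{sect_end}

\begin{proof}[Proof of Theorem \ref{thm_main}]
We show that for suitable $\vartheta$ and $\delta$, the Green matrix of $Y$ is negative definite for all large $M$. Theorem \ref{thm_rumely} then gives infinitely many points of $Y\cap\cU(\overline\Z)$ lying totally in $\Omega$. By (\ref{eq_equi}), no hypersurface contains all the curves $Y$, so these points are Zariski dense.

Suppose that the Green matrix fails to be negative definite for infinitely many $M$. By (\ref{eq_compare}) and Theorem \ref{thm_limit}a), $\cE(u_M)$ is bounded. Pass to a subsequence along which the $n_j$ converge and Theorem \ref{thm_limit}b) applies. We obtain $N_0$, $u$ and $\cE_\R$ with
\begin{equation}\label{eq_final1}
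N_0^2\cdot L'^{\,n-1}+2\int_Xu\,\omega_{N_0}\wedge\omega'^{\,n-1}-\int_Xdu\wedge d^cu\wedge\omega^{n-1}\geq\cE_\R .
\end{equation}
By (\ref{eq_l1}) and (\ref{eq_equi}), $u$ is conjugation-invariant and $u\geq-g_{N_0}$. For $N:=N_0+u$, define
\begin{align*}
N^2\cdot L^{n-1}&:=N_0^2\cdot L^{n-1}+\int_X(2u\,\omega_{N_0}-du\wedge d^cu)\wedge\omega^{n-1},\\
\lambda:=N\cdot L^n&:=N_0\cdot L^n+\int_Xu\,\omega^n .
\end{align*}
In the rest of the proof, $c$ and $C$ are independent of $\delta$ and $\vartheta$.

By Proposition \ref{prop_conc}a), $L-\frac\epsilon2L_0$ is nef and $L-L_0$ is a uniformly bounded function. Since $L_0^n\cdot D_j>0$ for all $j$, (\ref{eq_pair}) gives
\begin{equation}\label{eq_final2}
\lambda\geq c,\qquad\int_X|u|\,\omega^n\leq\lambda+N_0\cdot L^n\leq\lambda+C .
\end{equation}
The current $\omega_V$ is smooth on the supports of the forms $\omega_{D_j'}$, and $\omega_A\leq C\omega$. Hence
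\[
|\omega_{N_0}\wedge(\omega'^{\,n-1}-\omega^{n-1})|\leq C\vartheta\,\omega^n .
\]
Writing the $D_j'$ as differences of nef divisors, we also get $|N_0^2\cdot(L'^{\,n-1}-L^{n-1})|\leq C\vartheta$. So (\ref{eq_final1}) implies
\begin{equation}\label{eq_final3}
N^2\cdot L^{n-1}\geq\cE_\R-C\vartheta(1+\lambda).
\end{equation}

On the other hand, (\ref{eq_neg}) holds for $N$ by approximation. Indeed, $\max(u,-T)$ dominates the continuous function $\max(-g_{N_0},-T)$. Smooth it by the heat kernel, add a small constant, and increase the $n_j$ slightly to rational numbers. This gives effective boundary divisors for which all the terms of (\ref{eq_neg}) converge to those of $N$.

We have $g_N=u$ on $K_\CC$. By Cauchy--Schwarz, Proposition \ref{prop_conc}b) and (\ref{eq_l3}),
\[
\Big(\int N\,d\mu_\delta\Big)^2\leq C\delta^{-n}\int_{K_\CC\cap\{\varrho\leq C_A\delta\}}u^2\,\omega_A^n\leq C\delta\,\vartheta^{1-n}\cE_\R .
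\]
Combining this with (\ref{eq_neg}) and (\ref{eq_final3}), we arrive at
\[
c\lambda^2+(1-C\delta\vartheta^{1-n})\,\cE_\R\leq C\vartheta(1+\lambda).
\]
By (\ref{eq_final2}), we can choose $\vartheta$ so small that $C\vartheta(1+\lambda)<c\lambda^2$ for all possible values of $\lambda$. We then choose $\delta$ so small that $C\delta\vartheta^{1-n}\leq1$. For these choices the last inequality is impossible, which completes the proof.
\end{proof}

\end{document}
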